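\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{re}[thm]{Remark}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[$W^{2,p}$ Estimates at Characteristic Points]{$W^{2,p}$ Estimates for Sub-Laplacians on Domains with Characteristic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global $W^{2,p}$ estimates are proved for the Dirichlet problem for sub-Laplacians on Carnot groups of step two. They hold for $1<p\le2$ on every bounded $C^{1,1}$ domain, with no assumption on the characteristic set, and are derived from interior estimates by two Whitney decompositions. The range of $p$ is optimal in the first Heisenberg group, and in every group of higher step there is a smooth domain on which the estimate fails for all $p$. We also characterize, in step two, the $C^2$ domains on which all $1<p<\infty$ are allowed.
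\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to carry the $L^p$ theory of sub-Laplacians up to the whole boundary, characteristic points included. We start from an idea of Li, Li and Zhang \cite{LLZ}, who obtained boundary $W^{2,p}$ estimates for uniformly elliptic equations by adding up interior estimates over a Whitney decomposition.

A Carnot group of step two is $\G=\R^m\times\R^k$, $k\ge1$, with the law
$$(x,t)\cdot(x',t')=\big(x+x',\,t+t'+\tfrac12\omega(x,x')\big),$$
where $\omega$ is bilinear and antisymmetric and its values span $\R^k$. Put
$$X_i=\partial_{x_i}+\tfrac12\omega(x,e_i)\cdot\nabla_t,\qquad \LL=\sum_{i=1}^mX_i^2,$$
so that $[X_i,X_j]=\omega(e_i,e_j)\cdot\nabla_t$. The \emph{characteristic set} $\Sigma$ of a domain $\Omega$ consists of the points where all $X_i$ are tangent to $\partial\Omega$. Let $W^{2,p}_X(\Omega)$ be the space of all $u$ with $u,X_iu,X_iX_ju\in L^p(\Omega)$. For bounded $\Omega$ it is contained in the Euclidean space $W^{1,p}(\Omega)$, so boundary values have their usual meaning. The main theorem reads as follows.

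\begin{thm}\label{main}
Let $1<p\le2$ and let $\Omega$ be a bounded $C^{1,1}$ domain in a Carnot group $\G$ of step two.

$(i)$ For every $f\in L^p(\Omega)$ there is a unique $u\in W^{2,p}_X(\Omega)\cap W^{1,p}_0(\Omega)$ with $-\LL u=f$, and
\begin{equation}\label{e:main}
\|u\|_{W^{2,p}_X(\Omega)}\le C\|f\|_{L^p(\Omega)},
\end{equation}
where $C$ depends on $\G$, $p$ and $\Omega$.

$(ii)$ Let $L=a^{ij}X_iX_j+b^iX_i+c$, where $(a^{ij})$ is symmetric, positive definite and continuous on $\bar\Omega$, and $b^i,c\in L^\infty(\Omega)$. If $u,g\in W^{2,p}_X(\Omega)$, $Lu=f$ and $u-g\in W_0^{1,p}(\Omega)$, then
$$\|u\|_{W^{2,p}_X(\Omega)}\le C\big(\|u\|_{L^p(\Omega)}+\|f\|_{L^p(\Omega)}+\|g\|_{W^{2,p}_X(\Omega)}\big),$$
where $C$ depends on $\G$, $p$, $\Omega$ and the coefficients.
\end{thm}

\begin{re}
$(i)$ The range of $p$ cannot be enlarged: for each $p>2$, \eqref{e:main} fails on some smooth domain in the Heisenberg group $\mathbb H^1$. Nor can the step be raised: every Carnot group of step at least three contains a smooth domain on which the estimate fails for all $1<p<\infty$. See Theorem \ref{t:counter}. We do not determine the best range of $p$ for individual step two groups other than $\mathbb H^1$.

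$(ii)$ If $\Omega=\{\phi>0\}$ with a $C^2$ defining function $\phi$, then Theorem \ref{main} $(i)$ holds for all $1<p<\infty$ if and only if $\LL\phi\le0$ on $\Sigma$. It also holds for all $1<p<\infty$ on every bounded convex $C^{1,1}$ domain, for example on Euclidean and Kor\'anyi balls. See Theorem \ref{t:all}.
\end{re}

Interior $W^{2,p}_X$ estimates are due to Folland and Stein \cite{FS}, Folland \cite{F} and Rothschild and Stein \cite{RS}, and to Bramanti and Brandolini \cite{BB} for nondivergence operators with discontinuous coefficients. Smoothness up to the non-characteristic part of the boundary goes back to Kohn and Nirenberg \cite{KN} and Derridj \cite{D}. Schauder estimates there were proved by Jerison \cite{J1} in the Heisenberg group, and in Carnot groups in \cite{BCC,BGM1,BGM2}. The recent theory of maximally subelliptic boundary value problems of Street \cite{S1,S2} is very general, but it too is confined to non-characteristic points.

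Characteristic points usually cannot be avoided. For instance, every smooth domain in $\mathbb H^1$ bounded by a topological sphere has one. Jerison \cite{J2} found the sharp H\"older regularity at generic isolated characteristic points in the Heisenberg group, and showed that the exponent can be arbitrarily small even when all data are smooth. Under exterior ball or convexity conditions, bounds for $Xu$ were obtained in \cite{LU,CGN}, and Garofalo and Vassilev \cite{GV} also bounded central derivatives under further geometric hypotheses. These works leave open whether the Calder\'on--Zygmund estimate \eqref{e:main} holds on a general smooth domain for any $p$ at all. To our knowledge it was not known even for $p=2$ in $\mathbb H^1$. Theorems \ref{main} and \ref{t:counter} answer this question for all Carnot groups.

The argument runs as follows. Write $\Omega=\{\phi>0\}$ and $\rho=(|X\phi|^2+|\phi|)^{1/2}$. Then $\rho$ vanishes exactly on $\Sigma$, and $\partial\Omega$ is almost flat at scales much smaller than $\rho$. On a Whitney ball $B$ of radius $r$, the interior estimate gives, for any constant $a$,
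$$\|X^2u\|_{L^p(B)}\le C\big(r^{-2}\|u-a\phi\|_{L^p(2B)}+\|f\|_{L^p(2B)}+|a||B|^{1/p}\big).$$
Here $a\phi$ replaces the affine function used in \cite{LLZ}. We choose $a$ by a pointwise $C^{1,\alpha}$ iteration between the scales $\rho$ and $r$. Summing over the balls, with a gain from the small volume of boundary layers as in \cite{LLZ}, we get
$$\|X^2u\|_{L^p(\Omega)}\le C\big(\|f\|_{L^p(\Omega)}+\|u/\rho^2\|_{L^p(\Omega)}\big).$$

The last term scales like $X^2u$ and is the real difficulty. To treat it we make a second Whitney decomposition, this time relative to $\Sigma$. If $f\ge0$, the mean of $u$ on each ball is controlled by the flux through the nearby boundary, as in the comparison of Green's function with harmonic measure in \cite{CFMS}. Summing again, we formally obtain
$$\|u/\rho^2\|_{L^2(\Omega)}^2\le C\|f\|_{L^2(\Omega)}^2+C\int_{\partial\Omega}|Xu|^2\,d\sigma .$$
Near $\Sigma$ the boundary is transversal to a central vector field $T$. Rellich's identity for $T$ (cf.\ \cite{JK}) bounds the boundary integral by $\|f\|_{L^2}\|Tu\|_{L^2}$ plus harmless terms. In step two $|Tu|\le C|X^2u|$, so the estimates close. None of these quantities is known in advance to be finite, and we therefore replace Rellich's identity by the translation argument of Savar\'e \cite{Sa}.

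Section 2 contains the Whitney decomposition and the volume estimates that go with it. Section 3 collects local estimates and ends with the first summation. In Section 4 we carry out the second summation and prove Theorem \ref{main}. Section 5 treats large $p$, and Section 6 gives the counterexamples.

\medskip
\noindent\textbf{Notation.}\\
1. $Xu=(X_iu)$ and $X^2u=(X_iX_ju)$, with Euclidean norms. $Q=m+2k$.\\
2. $d$ is the Carnot--Carath\'eodory distance and $B_r(z)$ its ball, so $|B_r(z)|=|B_1|r^Q$. We write $B_r=B_r(0)$, and $\lambda B$ for the concentric ball with $\lambda$ times the radius.\\
3. $N(x,t)=(|x|^4+|t|^2)^{1/4}$, which is comparable to $d(0,(x,t))$.\\
4. $W^{1,2}_{X,0}(D)$ is the closure of $C_0^\infty(D)$ in the norm $\|v\|_{L^2}+\|Xv\|_{L^2}$. Its elements, and right hand sides of equations, are extended by zero.\\
5. $\M$ is the Hardy--Littlewood maximal operator of $d$, acting on functions and measures.\\
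6. $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, and $\Lambda_h=\{0<\phi<h\}$.\\
7. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\G$, $p$ and $\phi$.

\section{Whitney decomposition}

Fix $\phi\in C^{1,1}(\G)$, constant outside a compact set, with $\Omega=\{\phi>0\}$, $\partial\Omega=\{\phi=0\}$ and $\nabla\phi\ne0$ on $\partial\Omega$. By Hardy's inequality, a function $u\in W^{1,p}(\Omega)$ lies in $W^{1,p}_0(\Omega)$ if and only if $u/\phi\in L^p(\Omega)$. Multiplying $\phi$ by a constant, we assume $|X^2\phi|\le1$. Integration along geodesics gives, for $y=(x,t)$,
\begin{equation}\label{e:taylor}
|X\phi(z\cdot y)-X\phi(z)|\le d(0,y),\qquad
|\phi(z\cdot y)-\phi(z)-X\phi(z)\cdot x|\le\tfrac12d(0,y)^2 .
\end{equation}
Define
$$\rho=(|X\phi|^2+|\phi|)^{1/2},\qquad \delta=\phi/\rho\ \text{ in }\Omega,\qquad\delta=0\ \text{ outside }\Omega .$$
Then $\Sigma=\{\rho=0\}$, $|\phi|\le\rho^2$ and $\delta\le\rho\le C$. Since $|X\rho^2|\le3\rho$, the function $\rho$ is $2$-Lipschitz and $\delta$ is $3$-Lipschitz with respect to $d$. In particular $B_{\delta(z)/3}(z)\subset\Omega$ for $z\in\Omega$.

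\begin{lemma}[Whitney decomposition]\label{l:whitney}
Let $\ell$ be a positive $\frac1{20}$-Lipschitz function on a bounded set $E\subset\G$. Then $E$ is covered by countably many balls $B^j=B_{r_j}(z_j)$, with $z_j\in E$ and $r_j=\ell(z_j)$, such that the balls $\frac15B^j$ are disjoint and the balls $2B^j$ have bounded overlap.
\end{lemma}

\begin{proof}
Apply Vitali's covering lemma to the balls $B_{\ell(z)/5}(z)$. If $2B^j$ meets $2B^l$, then $|r_j-r_l|\le(r_j+r_l)/10$. So the radii are comparable, and the overlap is bounded by a volume count.
\end{proof}

\begin{lemma}\label{l:layer}
If $z\in\Omega$, $0<R\le\rho(z)/8$ and $\sigma>0$, then the set $S=\{y\in\Omega\cap B_R(z):\delta(y)\le\sigma\}$ satisfies $|S|\le C\sigma R^{Q-1}$.
\end{lemma}

\begin{proof}
We may assume that $\sigma\le R/100$ and that $S$ contains a point $y_0$. Put $\rho_*=\rho(y_0)\ge6R$. Since $\phi(y_0)\le\sigma\rho_*\le\rho_*^2/600$, we have $|X\phi(y_0)|\ge0.99\rho_*$. Let $e=X\phi(y_0)/|X\phi(y_0)|$. By \eqref{e:taylor}, $e\cdot X\phi\ge\rho_*/4$ in $B_{3R}(z)$, while $0<\phi\le2\sigma\rho_*$ on $S$. Hence for each $y\in B_{2R}(z)$ the set of $s\in(-R,R)$ with $y\cdot(se,0)\in S$ has measure at most $8\sigma$. Right translations preserve Lebesgue measure, so integration in $y$ gives $2R|S|\le8\sigma|B_{2R}|$.
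\end{proof}

The next lemma takes the place of the counting of Whitney cubes in \cite{LLZ}.

\begin{lemma}\label{l:sum}
Let $0<\kappa\le1/100$, and let $B^j$ be the balls of Lemma \ref{l:whitney} for $E=\Omega$ and $\ell=\kappa\delta$. For $n\ge0$ put $\F^n=\{j:2^nr_j\le\rho(z_j)/100\}$. Then for $1<p<\infty$,
$$\sum_{j\in\F^n}|B^j|\Big(\fint_{2^nB^j}|H|\Big)^p\le C2^{-n}\|H\|_{L^p(\G)}^p,$$
where $C$ depends on $\G$, $p$ and $\kappa$.
\end{lemma}

\begin{proof}
The averages are at most $\|H\|_{L^\infty}$. By the Marcinkiewicz theorem, it suffices to show that the set $\mathcal A$ of $j\in\F^n$ with $\fint_{2^nB^j}|H|>\lambda$ satisfies
$$\sum_{j\in\mathcal A}|B^j|\le C2^{-n}\lambda^{-1}\|H\|_{L^1}.$$
By Vitali's lemma there is $\mathcal A'\subset\mathcal A$ such that the balls $2^nB^l$, $l\in\mathcal A'$, are disjoint, and each $j\in\mathcal A$ has some $l\in\mathcal A'$ with $r_j\le2r_l$ and $B^j\subset5\cdot2^nB^l$. On such a ball $B^j$ we have $0<\delta\le4r_l/\kappa$. Lemma \ref{l:layer} and the bounded overlap now give
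$$\sum_{j\in\mathcal A}|B^j|\le C\sum_{l\in\mathcal A'}r_l(2^nr_l)^{Q-1}\le C2^{-n}\sum_{l\in\mathcal A'}|2^nB^l|\le C2^{-n}\lambda^{-1}\|H\|_{L^1}.\qedhere$$
\end{proof}

We turn to the geometry near $\Sigma$. For $\tau=\omega(e_i,e_j)$ and $z=(x,t)$, write $z+s\tau=(x,t+s\tau)$. This translation is an isometry and commutes with every $X_l$. It is the composition of four flows of $\pm X_i,\pm X_j$, each for time $|s|^{1/2}$. Thus
\begin{equation}\label{e:half}
d(z,z+s\tau)\le4|s|^{1/2},\qquad\|v(\cdot+s\tau)-v\|_{L^2(\G)}\le4|s|^{1/2}\|Xv\|_{L^2(\G)}.
\end{equation}
At a point of $\Sigma$ we have $X\phi=0$, hence $\nabla_t\phi\ne0$. So $\Sigma$ is covered by a finite family $\mathcal U$ of balls such that each $U\in\mathcal U$ has a field $T=[X_i,X_j]=\tau\cdot\nabla_t$ with
\begin{equation}\label{e:trans}
T\phi\ge c_0>0\quad\text{in }4U .
\end{equation}
These balls also cover $\{\rho\le\rho_0\}$ when $\rho_0$ is small. If $\Sigma=\emptyset$, we take $\mathcal U=\emptyset$.

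\begin{lemma}\label{l:char}
There is $K_1>0$ with the following property. Let $K\ge1$, $U\in\mathcal U$, $z\in U$ and $\rho(z)\le100r$, where $r>0$ is small enough depending on $K$. Then
$$B_r(z\pm K_1r^2\tau)\subset\{\pm\phi>0\},\qquad|B_{Kr}(z)\cap\Lambda_h|\le C_K\,h\,r^{Q-2}\quad(h>0).$$
\end{lemma}

\begin{proof}
On $B_r(z)$ we have $|\phi|\le(102r)^2$, so the inclusions follow from \eqref{e:trans} with $K_1=103^2/c_0$. For $y\in B_{(K+4)r}(z)$, the set of $s\in(-r^2,r^2)$ with $y+s\tau\in\Lambda_h$ has measure at most $h/c_0$. Integration in $y$ gives the volume bound.
\end{proof}

\section{Preliminary results}

By \cite{F}, $-\LL$ has a fundamental solution which is smooth off the diagonal and comparable to $d^{2-Q}$. Let $\I g$ be the corresponding potential, so $-\LL\I g=g$. For a bounded open set $D$, let $G_Df\in W^{1,2}_{X,0}(D)$ be the weak solution of $-\LL u=f$ in $D$, and put $G=G_\Omega$. The following facts are standard consequences of the estimates for $\I$ in \cite{F} and the weak maximum principle; see also \cite{BLU}.

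\begin{lemma}\label{l:std}
$(i)$ Let $B$ be a ball of radius $r$, $1<p<\infty$, $v\in L^1(2B)$ and $\LL v\in L^p(2B)$. Then
$$\sum_{l=0}^2r^{l-2}\|X^lv\|_{L^p(B)}\le C\Big(\|\LL v\|_{L^p(2B)}+r^{Q/p-2}\fint_{2B}|v|\Big).$$
For the terms $l=0,1$ this also holds with $p=\infty$.

$(ii)$ If $f\in L^\infty(D)$ and $u=G_Df$, then $|u|\le G_D|f|\le\I|f|$, and $-\LL|u|\le|f|$ in $\G$.

$(iii)$ If $v,g\ge0$ and $-\LL v\le g$ in $B_r(z)$, and $z$ is a Lebesgue point of $v$, then
$$v(z)\le C\fint_{B_r(z)}v+Cr^2\M g(z).$$
\end{lemma}

Let $B$ be a ball and $D$ an open set. We call $v$ a \emph{null solution} for $(D,B)$ if $\LL v=0$ in $D\cap B$ and $\zeta v\in W^{1,2}_{X,0}(D)$ for all $\zeta\in C_0^\infty(B)$. Such a function satisfies Caccioppoli's inequality and $\LL|v|\ge0$ in $B$, so it is locally bounded by Lemma \ref{l:std} $(iii)$.

The next lemma is one step of a boundary $C^{1,\alpha}$ estimate, with $\alpha=1-\gamma$. Its proof is the compactness argument used in \cite{BGM1}.

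\begin{lemma}\label{l:flat}
Let $0<\gamma<1$. There are $\theta\in(0,\frac12)$ with $\theta^{-\gamma}\ge4$, and $\eps_0,C_0>0$, depending only on $\G$ and $\gamma$, such that the following holds. Let $\psi$ be continuous with $|\psi-e\cdot x|\le\eps_0$ in $B_1$ for a unit vector $e\in\R^m$, and let $v$ be a null solution for $(\{\psi>0\},B_1)$. Then there is $b\in\R$ with
$$|b|\le C_0\fint_{B_1}|v|,\qquad\theta^{-2}\fint_{B_\theta}|v-b\psi^+|\le\frac12\theta^{-\gamma}\fint_{B_1}|v| .$$
\end{lemma}

\begin{proof}
First let $v$ be a null solution for $(\{e\cdot x>0\},B_{1/2})$ with $|v|\le1$. We check that $v$ is smooth up to the boundary (cf.\ \cite{KN}), with bounds independent of $e$.

For $\tau=\omega(e_i,e_j)$, the difference $\Delta_sv=v(\cdot+s\tau)-v$ is again a null solution in a smaller ball. Using Caccioppoli's inequality and \eqref{e:half} three times, we get $\|\Delta_s^3v\|_{L^2}\le C|s|^{3/2}$ locally. Hence $\tau\cdot\nabla_tv\in L^2_{\rm loc}$, and it is a null solution. By iteration, all $\partial_t^\beta v$ are null solutions and belong locally to the Euclidean space $H^1$.

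The equation expresses $\Delta_xv$ through $\nabla_x\nabla_tv$ and $\nabla_t^2v$ with polynomial coefficients. So if all $\partial_t^\beta v$ are locally in $H^n$ up to the flat boundary, regularity for the Euclidean Dirichlet problem puts them in $H^{n+1}$. Thus $v$ has bounded $C^2$ norm in a fixed half ball, and by Taylor's formula
\begin{equation}\label{e:flat}
|b|\le C,\qquad|v-b(e\cdot x)^+|\le C\,d(0,\cdot)^2\quad\text{near }0
\end{equation}
for some $b$.

Now take $\psi_n$ and $v_n$ as in the lemma, with $\fint_{B_1}|v_n|=1$ and $\psi_n\to e\cdot x$ uniformly. The $v_n$ are bounded in $L^\infty(B_{2/3})$ by a constant depending only on $\G$, and the $Xv_n$ are bounded in $L^2(B_{2/3})$. So a subsequence converges in $L^2(B_{1/2})$ to some $v$. The limit vanishes on $\{e\cdot x<0\}$, solves $\LL v=0$ on $\{e\cdot x>0\}$, and has $Xv\in L^2(B_{1/2})$. Left translation by $(se,0)$, $s\downarrow0$, shows that it is a null solution. By \eqref{e:flat} there is $b$ with $|b|\le C_0$ and
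$$\lim_{n\to\infty}\theta^{-2}\fint_{B_\theta}|v_n-b\psi_n^+|\le C_0$$
for all small $\theta$, where $C_0$ depends only on $\G$. Fix $\theta$ so small that $\theta^{-\gamma}>2C_0+4$. The lemma follows by contradiction.
\end{proof}

\begin{lemma}\label{l:barrier}
There are $K\ge2$ and $\rho_0>0$ such that $\mathcal U$ covers $\{\rho\le\rho_0\}$ and the following holds. If $U\in\mathcal U$, $z\in U$, $r>0$ and $\rho(z)/100\le r\le\rho_0$, then $B_{Kr}(z)\subset2U$, Lemma \ref{l:char} applies, and there is $\eta\in C_0^\infty(B_{Kr}(z))$ with
$$0\le\eta\le C,\qquad|X\eta|\le C/r,\qquad\LL\eta\ge r^{-2}\chi_{B_{2r}(z)}\quad\text{in }\Omega .$$
\end{lemma}

\begin{proof}
Translate and dilate so that $z=0$ and $r=1$. By Lemma \ref{l:char}, the ball $B'=B_1((0,-K_1\tau))$ lies outside $\Omega$. Fix nonnegative $\psi_0,\psi_1\in C_0^\infty$ with $\psi_0=1$ on $B_2$ and $0\not\equiv\psi_1\in C_0^\infty(B')$. Take $A$ so large that $w=A\I\psi_1-\I\psi_0\ge2$ on $B_2$. Let $\Psi$ be smooth and convex, with $\Psi=0$ on $(-\infty,1]$ and $\Psi'=1$ on $[2,\infty)$.

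Then $\eta=\Psi(w)$ has compact support, since $w\to0$ at infinity. Outside $B'$ we have $\LL\eta\ge\Psi'(w)\psi_0\ge\chi_{B_2}$. The function $\eta$ depends only on $K_1$ and $\tau$. This determines $K$, and we then choose $\rho_0$ small.
\end{proof}

\begin{lemma}\label{l:unique}
If $\LL u=0$ in $\Omega$ and $u/\phi\in L^1(\Omega)$, then $u=0$.
\end{lemma}

\begin{proof}
Let $g\in C_0^\infty(\Omega)$ and $v=Gg$, which is bounded and smooth in $\Omega$. Constants in this proof may depend on $g$. We claim that
\begin{equation}\label{e:lip}
|v|\le C\phi/\rho^2,\qquad|Xv|\le C/\rho .
\end{equation}
Fix $z\in\Omega$ and put $r=\rho(z)$. For the first bound we may assume $\phi(z)\le r^2/2$, so that $|X\phi(z)|\ge r/\sqrt2$. On $W=\{y\in\Omega:N(z^{-1}y)<cr\}$, with $c$ small, the function
$$\psi(y)=r^{-2}\phi(y)+r^{-4}N(z^{-1}y)^4$$
satisfies $0\le\psi\le C$, $|X\psi|\ge1/(2r)$ and $|\LL\psi|\le Cr^{-2}$. For large $A$, the function $b=1-e^{-A\psi}\ge0$ therefore has $-\LL b\ge c'r^{-2}$ in $W$ and $b\ge c'$ on $\Omega\cap\partial W$. Hence $|v|\le Cb$ in $W$, which at $z$ is the first bound. Since $\phi/\rho^2=\delta/\rho$, the second bound follows from Lemma \ref{l:std} $(i)$ on $B_{\delta(z)/10}(z)$.

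Let $\xi=\xi_0(\phi/h)$, where $\xi_0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. By \eqref{e:lip}, $|2X\xi\cdot Xv+v\LL\xi|\le Ch^{-1}\chi_{\Lambda_{2h}}$. As $\int u\LL(\xi v)=0$, for small $h$ we get
$$\Big|\int ug\Big|\le C\int_{\Lambda_{2h}}|u|/\phi .$$
The right hand side tends to $0$ with $h$.
\end{proof}

We can now perform the first summation. It works for every $p$.

\begin{thm}\label{t:first}
Let $1<p<\infty$, $f\in L^\infty(\Omega)$ and $u=Gf$. For $s\ge0$ put $\Omega^s=\Omega\cap\{\rho>s\}$. Then
$$\|u\|_{W^{2,p}_X(\Omega^s)}+\|u/\phi\|_{L^p(\Omega^s)}\le C\big(\|f\|_p+\|u/\rho^2\|_{L^p(\Omega^{s/2})}\big),$$
where $C$ does not depend on $s$.
\end{thm}

\begin{proof}
Apply Lemma \ref{l:flat} with $\gamma=1/(2p)$. With $A\ge1$ to be chosen, put
$$\Phi(z,r)=\min_{a\in\R}\Big\{r^{-2}\fint_{B_r(z)}|u-a\phi^+|+A|a|\Big\}.$$
We claim that for suitable $A$ and $0<\eps\le\min\{\theta,1/200\}$,
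\begin{equation}\label{e:step}
\Phi(z,\theta r)\le\theta^{-\gamma}\Phi(z,r)+C\fint_{B_r(z)}|f|\qquad\text{if }z\in\Omega,\quad\delta(z)/\eps\le r\le\eps\rho(z).
\end{equation}

Let $B=B_r(z)$, let $a$ attain the minimum, and put
$$E=r^{-2}\fint_B|u-a\phi^+|,\qquad F=\fint_B|f| .$$
Write $u-a\phi^+=v+w$ with $w=G_{\Omega\cap B}(f+a\LL\phi)$. Then $v$ is a null solution for $(\Omega,B)$, and Lemma \ref{l:std} $(ii)$ gives $r^{-2}\fint_B|w|\le C(F+|a|)$.

Since $\phi(z)/\rho(z)^2=\delta(z)/\rho(z)\le\eps^2$, we have $|X\phi(z)|\ge\rho(z)/2$. By \eqref{e:taylor}, after rescaling $B$ to $B_1$, the function $\phi/(r|X\phi(z)|)$ differs from some $e\cdot x$ by at most $3\eps$. If $3\eps\le\eps_0$, Lemma \ref{l:flat} gives a number $a'=b/(r|X\phi(z)|)$ with
$$(\theta r)^{-2}\fint_{\theta B}|u-(a+a')\phi^+|\le\tfrac12\theta^{-\gamma}E+C_1(F+|a|),\qquad|a'|\le C_1\eps(E+F+|a|).$$
Here $C_1\ge1$ is independent of $A$ and $\eps$. Take $A=C_1$ and $\eps\le C_1^{-2}$. Then
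$$\Phi(z,\theta r)\le(\tfrac12\theta^{-\gamma}+1)E+3A|a|+(C_1+1)F,$$
and \eqref{e:step} follows because $\theta^{-\gamma}\ge4$.

Let $B^j$ be the Whitney balls of Lemma \ref{l:sum} with $\kappa=\eps/2$. Consider only those which meet $\Omega^s$, and put $H=|f|+|u|\rho^{-2}\chi_{\Omega^{s/2}}$. Fix $j$, let $R_l=\theta^l\eps\rho(z_j)$, and let $J\ge0$ be the first index with $R_J<\delta(z_j)/\eps$. Then $2r_j\le R_J\le Cr_j$.

On $B_{R_0}(z_j)$ the function $\rho$ is comparable to $R_0$ and exceeds $s/2$. Taking $a=0$, we find $\Phi(z_j,R_0)\le C\fint_{B_{R_0}(z_j)}H$. Iterating \eqref{e:step}, and enlarging each $R_l$ to the next number of the form $2^nr_j$, we obtain
\begin{equation}\label{e:phi}
\Phi_j:=\Phi(z_j,R_J)\le C\sum_{l=0}^J\Big(\frac{R_l}{r_j}\Big)^\gamma\fint_{B_{R_l}(z_j)}H\le C\sum_{n:\,j\in\F^n}2^{n\gamma}\fint_{2^nB^j}H .
\end{equation}

Let $a$ attain the minimum in $\Phi_j$, and apply Lemma \ref{l:std} $(i)$ to $u-a\phi$ on $2B^j\subset\Omega$. Since $\phi\ge\delta^2\ge cr_j^2$ on $B^j$, this gives
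$$\|u\|_{W^{2,p}_X(B^j)}^p+\|u/\phi\|_{L^p(B^j)}^p\le C\|f\|_{L^p(2B^j)}^p+C|B^j|\Phi_j^p .$$
We sum over $j$. By \eqref{e:phi}, Minkowski's inequality and Lemma \ref{l:sum},
$$\Big(\sum_j|B^j|\Phi_j^p\Big)^{1/p}\le C\sum_{n\ge0}2^{n(\gamma-1/p)}\|H\|_p\le C\|H\|_p .\qedhere$$
\end{proof}

\section{$W^{2,p}$ estimate for the sub-Laplacian on $C^{1,1}$ domains}

In view of Theorem \ref{t:first}, what remains is the following inequality.

\begin{thm}\label{t:second}
If $1<p\le2$ and $f\in L^\infty(\Omega)$, then $\|Gf/\rho^2\|_p\le C\|f\|_p$.
\end{thm}

\begin{proof}
Since $|Gf|\le G|f|$, we may assume $f\ge0$. Let $u=Gf\ge0$, and let $K$ and $\rho_0$ be as in Lemma \ref{l:barrier}. As $\Omega$ is bounded, $u\le\I f\le C\M f$ in $\Omega$, which takes care of the region $\{\rho>\rho_0\}$. By the Marcinkiewicz theorem, it is enough to prove the estimate of weak type $(1,1)$ and the case $p=2$.

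By Lemma \ref{l:std} $(ii)$, $\mu=\LL u+f$ is a nonnegative measure on $\G$ with compact support. Its total mass is $\|f\|_1$. Let $z\in\Omega$ with $r=\rho(z)\le\rho_0$, and take $\eta$ from Lemma \ref{l:barrier}. Then
$$r^{-2}\int_{B_r(z)}u\le\int u\LL\eta\le\int\eta\,d\mu\le C\mu(B_{Kr}(z)).$$
With Lemma \ref{l:std} $(iii)$ this gives $u/\rho^2\le C(\M\mu+\M f)$ in $\Omega$. The weak type estimate follows from the maximal theorem.

For $p=2$ we introduce, for small $h>0$,
$$\rho_h=(\rho^2+h)^{1/2},\qquad I(h)=\|u/\rho_h^2\|_2<\infty,\qquad\Theta=|Xu|+h^{-1/2}u .$$
The next lemma is our substitute for Rellich's identity.

\begin{lemma}\label{l:rellich}
For $U\in\mathcal U$ and all small $h$,
$$\frac1h\int_{2U\cap\Lambda_h}\Theta^2\le C\|f\|_2\big(\|f\|_2+I(h)\big).$$
\end{lemma}

\begin{proof}
Take $\zeta\in C_0^\infty(3U)$ with $\zeta=1$ on $2U$, and put $v=\zeta u$. Then $-\LL v=g$ in $\Omega$, and $\|g\|_2\le C\|f\|_2$ by the energy estimate. Let
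$$s=h/c_0,\qquad v_s=v(\cdot-s\tau),\qquad w=v-v_s .$$
By \eqref{e:trans}, $v_s$ and $v_{2s}$ are supported in $\{\phi\ge h\}$. So $w\in W^{1,2}_{X,0}(\Omega)$. Since $\|Xv_s\|_2=\|Xv\|_2$,
$$\|Xw\|_2^2=2\int Xv\cdot Xw=2\int gw\le C\|f\|_2\|w\|_2 .$$
On $\Lambda_h$ we have $w=v$ and $w(\cdot-s\tau)=v_s-v_{2s}=0$. Hence, by \eqref{e:half},
\begin{equation}\label{e:savare}
\int_{\Lambda_h}\big(|Xv|^2+h^{-1}v^2\big)\le C\|Xw\|_2^2\le C\|f\|_2\|w\|_2 .
\end{equation}

It remains to estimate $w$. By Theorem \ref{t:first}, both $Tu$ and $u/\phi$ have $L^2$ norm at most $C(\|f\|_2+I(h))$ on $\Omega\cap\{\rho>\sqrt s\}$. Cutting off with $\xi_0(\phi/\sigma)$, $\sigma\to0$, where $\xi_0$ is as in Lemma \ref{l:unique}, we see that the zero extension of $v$ satisfies
$$\|Tv\|_{L^2(\{\rho>\sqrt s\})}\le C\big(\|f\|_2+I(h)\big).$$
By \eqref{e:half}, $\rho$ differs from $\rho(z)$ by at most $8\sqrt s$ on the segment from $z-s\tau$ to $z$. We integrate $Tv$ along this segment if $\rho(z)>10\sqrt s$, and use $|w|\le|v|+|v_s|$ otherwise. This gives
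$$\|w\|_2\le s\|Tv\|_{L^2(\{\rho>\sqrt s\})}+2\|v\|_{L^2(\{\rho\le18\sqrt s\})}\le Ch\big(\|f\|_2+I(h)\big).$$
Insert this into \eqref{e:savare}.
\end{proof}

We return to the proof of Theorem \ref{t:second}. Let $h\le\rho_0^2$, and let $B^j$ be the balls of Lemma \ref{l:whitney} for $E=\Omega\cap\{\rho\le\rho_0\}$ and $\ell=\rho_h/100$. Fix $j$, let $\eta$ be given by Lemma \ref{l:barrier} for $z=z_j$ and $r=r_j$, and put $\xi=\min\{\phi^+/h,1\}$. Testing the equation with $\eta\xi\ge0$, we get
$$0\le\int Xu\cdot X(\eta\xi)=-\int u\xi\,\LL\eta+\int X\xi\cdot(\eta Xu-uX\eta).$$
Now $|X\xi|\le h^{-1}\rho_h\chi_{\Lambda_h}$ and $r_j\ge\sqrt h/100$. Also, $\xi=1$ in $\Omega\setminus\Lambda_h$, and $r_j^{-2}u\le Ch^{-1}\rho_h\Theta$. Therefore
$$r_j^{-2}\int_{2B^j}u\le\frac Ch\int_{KB^j\cap\Lambda_h}\rho_h\Theta .$$
By the Cauchy--Schwarz inequality and the volume bound in Lemma \ref{l:char},
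$$|B^j|\Big(r_j^{-2}\fint_{2B^j}u\Big)^2\le\frac Ch\int_{KB^j\cap\Lambda_h}\Big(\frac{\rho_h}{r_j}\Big)^2\Theta^2 .$$
On $B^j$, the function $\rho_h$ is comparable to $r_j$. So Lemma \ref{l:std} $(iii)$ yields
\begin{equation}\label{e:ball}
\int_{B^j}\frac{u^2}{\rho_h^4}\le C\int_{B^j}(\M f)^2+\frac Ch\int_{KB^j\cap\Lambda_h}\Big(\frac{\rho_h}{r_j}\Big)^2\Theta^2 .
\end{equation}

The balls $KB^j$ need not have bounded overlap, but the weight compensates for this. If $y\in KB^j$, then $\rho_h(y)\le(100+2K)r_j$. Since the balls $\frac15B^j$ are disjoint, at most $C$ indices $j$ with $y\in KB^j$ have $r_j$ in a given dyadic interval. Summing a geometric series, we find
$$\sum_j\chi_{KB^j}(y)\big(\rho_h(y)/r_j\big)^2\le C .$$
Each $KB^j$ lies in some $2U$. Adding up \eqref{e:ball} and using Lemma \ref{l:rellich}, we conclude that
$$I(h)^2\le C\|f\|_2^2+\frac Ch\sum_{U\in\mathcal U}\int_{2U\cap\Lambda_h}\Theta^2\le C\|f\|_2^2+C\|f\|_2\,I(h).$$
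As $I(h)$ is finite, $I(h)\le C\|f\|_2$. Letting $h\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(i)$ For bounded $f$, Theorem \ref{t:first} with $s=0$ and Theorem \ref{t:second} give
$$\|Gf\|_{W^{2,p}_X(\Omega)}+\|Gf/\phi\|_p\le C\|f\|_p .$$
In particular $Gf\in W^{1,p}_0(\Omega)$. Existence and \eqref{e:main} follow by density. Uniqueness follows from Hardy's inequality and Lemma \ref{l:unique}.

$(ii)$ Subtracting $g$, we may assume $g=0$. For $z_0\in\bar\Omega$, a linear change of the variable $x$ turns $a^{ij}(z_0)X_iX_j$ into the sub-Laplacian of an isomorphic group. So $(i)$ applies to this operator. By continuity of $a^{ij}$,
$$\|v\|_{W^{2,p}_X(\Omega)}\le C\|a^{ij}X_iX_jv\|_p$$
for all $v\in W^{2,p}_X(\Omega)\cap W^{1,p}_0(\Omega)$ supported in a small neighborhood of $z_0$. A finite partition of unity then gives
$$\|u\|_{W^{2,p}_X(\Omega)}\le C\big(\|Lu\|_p+\|Xu\|_p+\|u\|_p\big).$$
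The term $\|Xu\|_p$ is absorbed by means of the inequality $\|Xu\|_p^2\le C\|u\|_p\|\LL u\|_p$ (cf.\ \cite{CD}). By $(i)$ it suffices to verify this when $\LL u$ is bounded. Testing with $(u^2+\sigma)^{(p-2)/2}u$ gives
$$(p-1)\int(u^2+\sigma)^{(p-2)/2}|Xu|^2\le\|\LL u\|_p\|u\|_p^{p-1},$$
and the inequality follows from H\"older's inequality as $\sigma\to0$.
\end{proof}

\section{Large exponents}

We now describe the domains for which no restriction on $p$ is needed.

\begin{thm}\label{t:all}
Let $\G$ have step two, and let $\Omega$ be a bounded domain with a $C^{1,1}$ defining function $\phi$ as in Section 2. Suppose that
\begin{equation}\label{e:H}
\lim_{s\to0}\|(\LL\phi)^+\|_{L^\infty(\Omega\cap\{\rho\le s\})}=0 .
\end{equation}
Then Theorem \ref{main} $(i)$ holds for all $1<p<\infty$. If $\phi\in C^2$, then \eqref{e:H} means that $\LL\phi\le0$ on $\Sigma$, and this condition is also necessary.
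\end{thm}

Convex $C^{1,1}$ domains satisfy \eqref{e:H}. Indeed, near $\partial\Omega$ one may take for $\phi$ a multiple of the signed Euclidean distance, which is concave, and the integral curves of each $X_i$ are straight lines. For the proof we need a Hardy inequality which again relies on the step being two.

\begin{lemma}\label{l:hardy}
Let $U\in\mathcal U$, $h>0$ and $\varphi=\phi+h$. If $g\in W^{1,2}_{X,0}(\Omega)$ is supported in $2U$, then
$$\int g^2\le C\int\varphi|Xg|^2,$$
where $C$ does not depend on $h$.
\end{lemma}

\begin{proof}
It suffices to find a horizontal field $V=\sum V_lX_l$, Lipschitz on $\bar\Omega$, such that $|V|\le C\sqrt\varphi$ and $\dv V=\sum X_lV_l\ge\frac12$ in $\Omega\cap2U$. For then
$$\tfrac12\int g^2\le-2\int g\,Vg\le C\Big(\int g^2\Big)^{1/2}\Big(\int\varphi|Xg|^2\Big)^{1/2}.$$

Put $q=|X\phi|^2/\varphi$ and $V'=(1+q)^{-1}\sum_l(X_l\phi)X_l$. Then $|V'|\le\sqrt\varphi$. Since $(1+q)^{-1}=\varphi/(\varphi+|X\phi|^2)$ and $|X^2\phi|\le1$, direct differentiation gives
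$$\dv V'\ge1-\frac{C_2}{1+q}.$$
Next let $T=[X_i,X_j]$ be the field in \eqref{e:trans}, and put $Y=(X_j\phi)X_i-(X_i\phi)X_j$. Then
$$\dv Y=T\phi\ge c_0,\qquad Y\varphi=0,\qquad|Y|\le\sqrt{q\varphi},\qquad|Yq|\le2q .$$
Let $A=C_2/c_0$. Using a logarithmic cutoff, choose a Lipschitz function $\beta:[0,\infty)\to[0,1]$ with compact support, such that $\beta=1$ on $[0,4C_2]$ and $|q\beta'(q)|\le1/(8A)$. The field $V=V'+A\beta(q)Y$ satisfies $|V|\le C\sqrt\varphi$ and
$$\dv V\ge1-\frac{C_2}{1+q}+C_2\beta(q)-\frac14\ge\frac12 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Assume \eqref{e:H} and let $p>2$. Since $\phi\le\rho^2$, the proof of Theorem \ref{main} $(i)$ applies once we know that $\|u/\phi\|_p\le C\|f\|_p$ for $u=Gf$ with $0\le f\in L^\infty(\Omega)$.

Put $\varphi=\phi+h$, $w=u/\varphi$ and $g=w^{p/2}$. These last two functions are bounded and lie in $W^{1,2}_{X,0}(\Omega)$. Testing the equation with $w^{p-1}$ gives
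$$\int fw^{p-1}=\frac{4(p-1)}{p^2}\int\varphi|Xg|^2-\frac{p-1}p\int g^2\LL\phi .$$
Apply Lemma \ref{l:hardy} to $\zeta g$ for each $U\in\mathcal U$, where $\zeta\in C_0^\infty(2U)$ equals $1$ on $U$. For $0<s\le\rho_0$ we obtain
$$\int_\Omega w^p\le C\|f\|_p\|w\|_p^{p-1}+C\int_{\Omega\cap\{\rho\le s\}}\big((\LL\phi)^++s^2+h\big)w^p+C\int_{\Omega^s}w^p,$$
with $C$ independent of $s$ and $h\le1$. By \eqref{e:H} we can fix $s$ so that the middle term is absorbed for all small $h$. The last term is at most $C\|f\|_p^p$, by Theorem \ref{t:first} and the bound $\|u\|_p\le C\|f\|_p$. Hence $\|w\|_p\le C\|f\|_p$, and we let $h\to0$.

Conversely, let $\phi\in C^2$ and suppose that $\LL\phi>0$ at a point of $\Sigma$, which we translate to $0$. For small $r$, in $W=\Omega\cap\{N<r\}$ we have $\LL\phi\ge c$, $|X\phi|\le CN$ and $\phi\le CN^2$. Thus, for a small fixed $\beta>0$,
$$\LL(\phi N^{-\beta})\ge(c-C\beta)N^{-\beta}\ge0\quad\text{in }W .$$
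The function $b=\phi\,(N^{-\beta}-r^{-\beta})\in W^{1,2}_{X,0}(W)$ then has $-\LL b$ bounded above. By comparison, $G1\ge c'b$ in $W$. So $G1/\phi\ge c''N^{-\beta}$ near $0$ in $\Omega$.

By Lemma \ref{l:char}, for all small $\sigma$ the set $\Omega\cap\{N<C\sigma\}$ contains a ball of radius $\sigma$. It follows that $G1/\phi\notin L^p(\Omega)$ for $p>Q/\beta$. For such $p\ge2$, a solution of $-\LL u=1$ in $W^{1,p}_0(\Omega)$ would equal $G1$ and would violate Hardy's inequality.
\end{proof}

\section{Counterexamples}

Part $(i)$ below is Jerison's example \cite{J2}, read in Sobolev spaces. Part $(ii)$ is related in spirit to the examples of Hansen and Hueber \cite{HH} on Wiener regularity in groups of higher step.

\begin{thm}\label{t:counter}
$(i)$ For every $p>2$ there are a bounded smooth domain $\Omega\subset\mathbb H^1$ and $f\in C^\infty(\bar\Omega)$ such that $-\LL u=f$ has no solution in $W^{2,p}_X(\Omega)\cap W^{1,p}_0(\Omega)$.

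$(ii)$ Every Carnot group of step at least three contains a bounded smooth domain $\Omega$ such that, for every $1<p<\infty$,
$$\sup\Big\{\frac{\|X^2u\|_p}{\|\LL u\|_p+\|u\|_p}:\ 0\not\equiv u\in C^\infty(\bar\Omega),\ u=0\text{ on }\partial\Omega\Big\}=\infty .$$
\end{thm}

\begin{proof}
$(i)$ Here $m=2$, $k=1$, $\omega(x,x')=x_1x_2'-x_2x_1'$ and $Q=4$. On functions of $s=|x|^2/4$ and $t$,
$$\LL=s\big(\partial_s^2+s^{-1}\partial_s+\partial_t^2\big),$$
which is $s$ times the axially symmetric Laplacian of $\R^3$. Let $0<\nu<1-2/p$, and let $P_\nu$ be the Legendre function. We have $P_\nu(1)=1$ and $P_\nu(\mu)\to-\infty$ as $\mu\to-1$, so $P_\nu$ has a zero in $(-1,1)$. Hence, for some $\lambda\in\R$, the function
$$v=R^\nu P_\nu(t/R),\qquad R=(s^2+t^2)^{1/2},$$
solves $\LL v=0$ in $\{t>\lambda|x|^2\}$ and vanishes on the boundary of this set. It is smooth on the closure except at $0$, and it is homogeneous of degree $2\nu$.

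Let $\Omega$ be a bounded smooth domain which agrees with $\{t>\lambda|x|^2\}$ near $0$. Let $\zeta$ be a cutoff with small support, equal to $1$ near $0$. Then $\zeta v\in W^{1,2}_{X,0}(\Omega)$ and $f=-\LL(\zeta v)\in C^\infty(\bar\Omega)$. Any solution in $W^{1,p}_0(\Omega)$ must equal $\zeta v$. But $[X_1,X_2]v=\partial_tv\not\equiv0$ is homogeneous of degree $2\nu-2$, and $(2-2\nu)p>4$. So $\zeta v\notin W^{2,p}_X(\Omega)$.

$(ii)$ Use exponential coordinates adapted to the stratification. Let $x'=(x_1,x_2)$ be two coordinates of the first layer and $y$ a coordinate of the third layer. On functions of the first layer variables, $X_i$ acts as $\partial_{x_i}$. Therefore $\LL\log|x'|=0$ for $x'\ne0$.

Let $\Omega$ be a bounded smooth domain which agrees with $\{|x'|^2>y\}$ near $0$. Fix $\zeta\in C_0^\infty(\{y>0\})$ equal to $1$ near a point where $x'=0$ and $y=1$. For small $R>0$ put
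$$v_R=\zeta\log\frac{|x'|^2}{Ry}\quad\text{in }D_R=\{|x'|^2>Ry\}.$$
On $D_R\cap\operatorname{supp}\zeta$ we have $|x'|\ge c\sqrt R$ and $|v_R|+|\LL v_R|\le C(|\log R|+|x'|^{-1})$. Where $\zeta=1$, we have $|X_1X_2v_R|\ge4|x_1x_2||x'|^{-4}-C$. Hence
\begin{gather*}
\|v_R\|_{L^p(D_R)}+\|\LL v_R\|_{L^p(D_R)}\le C|\log R|\big(1+R^{1/p-1/2}\big),\\
\|X^2v_R\|_{L^p(D_R)}\ge cR^{1/p-1}-C .
\end{gather*}
Since $p>1$, the ratio of the second quantity to the first tends to infinity as $R\to0$.

The group dilation by the factor $R$ maps $D_R$ onto $\{|x'|^2>y\}$. For small $R$, it carries $v_R$ to a function $u_R\in C^\infty(\bar\Omega)$ which vanishes on $\partial\Omega$. Passing from $v_R$ to $u_R$ does not decrease the ratio, and $(ii)$ follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCC} A. Baldi, G. Citti, G. Cupini, Schauder estimates at the boundary for sub-laplacians in Carnot groups, Calc. Var. Partial Differential Equations 58 (2019).

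\bibitem{BGM1} A. Banerjee, N. Garofalo, I. H. Munive, Compactness methods for $\Gamma^{1,\alpha}$ boundary Schauder estimates in Carnot groups, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{BGM2} A. Banerjee, N. Garofalo, I. H. Munive, Higher order boundary Schauder estimates in Carnot groups, Math. Ann. 390 (2024).

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, Stratified Lie Groups and Potential Theory for their Sub-Laplacians, Springer, 2007.

\bibitem{BB} M. Bramanti, L. Brandolini, $L^p$ estimates for nonvariational hypoelliptic operators with VMO coefficients, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, Boundary behavior of nonnegative solutions of elliptic operators in divergence form, Indiana Univ. Math. J. 30 (1981).

\bibitem{CGN} L. Capogna, N. Garofalo, D.-M. Nhieu, Properties of harmonic measures in the Dirichlet problem for nilpotent Lie groups of Heisenberg type, Amer. J. Math. 124 (2002).

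\bibitem{CD} T. Coulhon, X. T. Duong, Riesz transform and related inequalities on noncompact Riemannian manifolds, Comm. Pure Appl. Math. 56 (2003).

\bibitem{D} M. Derridj, Un probl\`eme aux limites pour une classe d'op\'erateurs du second ordre hypoelliptiques, Ann. Inst. Fourier 21 (1971).

\bibitem{F} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, Ark. Mat. 13 (1975).

\bibitem{FS} G. B. Folland, E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group, Comm. Pure Appl. Math. 27 (1974).

\bibitem{GV} N. Garofalo, D. Vassilev, Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups, Math. Ann. 318 (2000).

\bibitem{HH} W. Hansen, H. Hueber, The Dirichlet problem for sublaplacians on nilpotent Lie groups: geometric criteria for regularity, Math. Ann. 276 (1987).

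\bibitem{J1} D. Jerison, The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I, J. Funct. Anal. 43 (1981).

\bibitem{J2} D. Jerison, The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, II, J. Funct. Anal. 43 (1981).

\bibitem{JK} D. Jerison, C. Kenig, The Dirichlet problem in non-smooth domains, Ann. of Math. 113 (1981).

\bibitem{KN} J. J. Kohn, L. Nirenberg, Non-coercive boundary value problems, Comm. Pure Appl. Math. 18 (1965).

\bibitem{LU} E. Lanconelli, F. Uguzzoni, On the Poisson kernel for the Kohn Laplacian, Rend. Mat. Appl. 17 (1997).

\bibitem{LLZ} D. Li, X. Li, K. Zhang, $W^{2,p}$ estimates for elliptic equations on $C^{1,\alpha}$ domains, arXiv preprint, January 2022.

\bibitem{RS} L. P. Rothschild, E. M. Stein, Hypoelliptic differential operators and nilpotent groups, Acta Math. 137 (1976).

\bibitem{Sa} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, J. Funct. Anal. 152 (1998).

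\bibitem{S1} B. Street, A priori estimates for maximally subelliptic quadratic forms, arXiv:2602.02441.

\bibitem{S2} B. Street, Higher-order Gaussian bounds for maximally subelliptic boundary value problems, arXiv:2609.00245.

\end{thebibliography}

\end{document}
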